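\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{PP}{Cyclic Parameter Problem}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Essential dimension of cyclic groups of order $p^aq^b$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the essential dimension over $\Q$ of all abelian groups of order $2^a3^b$. For the cyclic group it is $2^{a-1}+3^{b-1}$. We also prove that the cyclic group of order $p^aq^b$ has the conjectured essential dimension $p^{a-1}+q^{b-1}-1$ over $\Q(\zeta_{pq})$, for all distinct primes $p,q$ with $q$ odd and $p^{q-1}\not\equiv1\pmod{q^2}$. The same method shows that $\ed_{\Q}(\Z/p^a)>p^{a-1}$ for every prime $p\geq5$.
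\end{abstract}
\maketitle

\section*{Introduction}

This article deals with a classical question of constructive Galois theory:

\begin{PP}
Let $k$ be a field of characteristic zero. How many algebraically independent parameters are needed to define an arbitrary cyclic extension of degree $n$ of an arbitrary field containing $k$?
\end{PP}

The number in question is the essential dimension $\ed_k(\Z/n)$ of Buhler and Reichstein \cite{BR}. For a finite group $G$, the integer $\ed_k(G)$ is the least $e$ such that every $G$-torsor over a field $K\supset k$ is defined over an intermediate field of transcendence degree at most $e$ over $k$. It bounds from below the number of parameters of a generic polynomial for $G$ (see \cite[Chapter 8]{JLY}).

Kummer theory gives the answer $1$ when $k$ contains a primitive $n$-th root of unity $\zeta_n$. For a prime power $n=p^a$, Florence \cite{Fl} and Karpenko and Merkurjev \cite{KM} proved that the answer is $[k(\zeta_n):k]$ as soon as $\zeta_p\in k$. Combined with a construction of Ledet \cite{Le}, this gives
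\begin{equation}\label{eq:ledet}
p^{a-1}\leq\ed_{\Q}(\Z/p^a)\leq\varphi(p-1)\,p^{a-1},
\end{equation}
which settles the problem over $\Q$ for powers of $2$ and for powers of $3$.

Much less is known when $n=p_1^{a_1}\cdots p_r^{a_r}$ has several prime factors. Over $\Q$, a single factor $2$ costs exactly one parameter \cite[Section 5]{BR}. If $k$ contains all the $\zeta_{p_i}$, then Wong \cite{Wo} showed that
\begin{equation}\label{eq:wong}
\ed_k(\Z/n)\leq\sum_{i=1}^r[k(\zeta_{p_i^{a_i}}):k]-r+1.
\end{equation}
Equality is predicted (see \cite{Wo,Lo}) by a conjecture of Colliot-Th\'el\`ene, Karpenko and Merkurjev on Severi--Brauer varieties. These authors proved their conjecture for algebras of degree $6$ by means of the classification of rational surfaces \cite{CKM}, which covers for instance $n=36$. The difficulty in going further is that the lower bounds of \cite{Fl,KM} survive finite extensions of degree prime to $p$, and so detect only one Sylow subgroup at a time (see \cite[Section 5]{Re}).

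Our aim is to give a lower bound in which the contributions of two primes add up. We place ourselves over a discretely valued field of residue characteristic $p$, chosen so that the $p$-power cyclotomic extension has a purely inseparable residue extension \emph{of exponent one}. Over such a field we construct a $\Z/p^a$-torsor with a rigidity property: the residue field of each of its fields of definition contains $p^{a-1}-1$ elements prescribed in advance. These elements can then be treated as constants while the second prime is studied on the residue field. Over the rational numbers, the outcome is the following.

\begin{thm*}
Let $G=\prod_i\Z/2^{a_i}\times\prod_j\Z/3^{b_j}$, with all $a_i,b_j\geq1$. Then
\[\ed_{\Q}(G)=\sum_i2^{a_i-1}+\sum_j3^{b_j-1}.\]
In particular, $\ed_{\Q}(\Z/2^a3^b)=2^{a-1}+3^{b-1}$ for all $a,b\geq1$.
\end{thm*}

Reduction modulo $p$ has been used before to bound essential dimension, by Brosnan, Reichstein and Vistoli \cite{BRV} in tame situations and by Farb, Kisin and Wolfson \cite{FKW} in wild ones. The rigidity that we exploit is of the same kind as that found by Totaro \cite{To} for quasilinear quadrics in characteristic $2$.

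\smallskip
The text is divided into four sections.

The first one describes cyclic torsors by resolvents and builds the valued fields that we need. The rigid torsors are constructed in the second.

Section 3 contains the proof of the theorem above. We also show there that \eqref{eq:wong} is an equality in the following case.

\begin{thm*}
Let $p$ and $q$ be distinct primes such that $q$ is odd and $p^{q-1}\not\equiv1\pmod{q^2}$. Then, for all $a,b\geq1$,
\[\ed_{\Q(\zeta_{pq})}(\Z/p^aq^b)=p^{a-1}+q^{b-1}-1.\]
\end{thm*}

In Section 4 we return to prime powers, and prove that the left inequality in \eqref{eq:ledet} is strict for every $p\geq5$.

These results do not solve the Cyclic Parameter Problem in full. We determine neither $\ed_{\Q}(\Z/p^a)$ for $p\geq5$, nor whether \eqref{eq:wong} is sharp for three or more primes.

\section{Resolvents and inseparable residue extensions}

All groups whose torsors we consider are finite and abelian. Thus $H^1(K,G)$ is the group of continuous homomorphisms $\Gal(K^s/K)\to G$, where $K^s$ is a separable closure of $K$. A class is \emph{defined over} a subfield $K_0$ if it comes from $H^1(K_0,G)$. Unless we say otherwise, valuations are discrete of rank one. We write $\OO_K$ for the valuation ring of a valued field $K$ and $\ov K$ for its residue field.

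We will use three known facts.
\begin{enumerate}
\item[(F1)] One has $\ed_{k'}(G)\leq\ed_k(G)$ for every extension $k'/k$, and $\ed_k(G\times H)\leq\ed_k(G)+\ed_k(H)$. See \cite{BF}.
\item[(F2)] Let $B$ be an infinite field and let $H$ permute the variables $y_h$, $h\in H$, by translation. Then every field of definition containing $B$ of the $H$-torsor $B(y_h)/B(y_h)^H$ has transcendence degree at least $\ed_B(H)$ over $B$. See \cite{BF}.
\item[(F3)] If $q$ is prime and $B$ is a field of characteristic different from $q$ containing $\zeta_q$, then $\ed_B(\prod_j\Z/q^{b_j})=\sum_j[B(\zeta_{q^{b_j}}):B]$. See \cite[Theorem 4.1 and Section 5]{KM}.
\end{enumerate}

\subsection{Resolvents of cyclic torsors}

Let $k$ be a field of characteristic zero, let $n$ be a power of a prime $p$, and put $\zeta=\zeta_n$, $L=k(\zeta)$ and $\Gamma=\Gal(L/k)$. For a field $K\supset k$ we write $L_K=L\otimes_kK$. The group $L_{K^s}^{\times}$ carries an action of $\Z[\Gamma]$ through the first factor, which we write exponentially, and a commuting action of $\Gal(K^s/K)$ through the second. We identify $\Z/n$ with the subgroup generated by $\zeta\otimes1$, on which $\Gal(K^s/K)$ acts trivially.

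A \emph{resolvent} of $\alpha\in H^1(K,\Z/n)$ is an element $x\in L_{K^s}^{\times}$ such that $\gamma(x)=\alpha(\gamma)x$ for all $\gamma\in\Gal(K^s/K)$. Every class has a resolvent, by Hilbert's Theorem 90.

\begin{lemma}\label{lem:descent}
Let $x$ be a resolvent of $\alpha\in H^1(K,\Z/n)$, and suppose that $\alpha$ is defined over an intermediate field $K_0$. Then there is $h\in L_K^{\times}$ such that $(xh)^{\rho}\in L_{K_0}$ for all $\rho\in\Z[\Gamma]$ satisfying $\zeta^{\rho}=1$.
\end{lemma}

\begin{proof}
Let $x_0$ be a resolvent of a class over $K_0$ that induces $\alpha$. Then $h=x_0/x$ is fixed by $\Gal(K^s/K)$, and $x_0^{\rho}$ is fixed by $\Gal(K_0^s/K_0)$.
\end{proof}

Conversely, some of the invariants $x^{\rho}$ can be prescribed almost freely.

\begin{lemma}\label{lem:exist}
Let $K\supset k$ be a field.
\begin{enumerate}
\item Suppose that $\Gamma$ is generated by an element $\sigma:\zeta\mapsto\zeta^g$ of order $D$, where $g>1$ and $n$ is the largest power of $p$ dividing $g^D-1$. For every $t\in L_K^{\times}$, some class in $H^1(K,\Z/n)$ has a resolvent $x$ such that
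\[x^{\sigma-g}=t^m,\qquad\text{with }m\equiv1\pmod p.\]
\item Suppose that $p=2$, $n\geq4$ and $\Gamma=(\Z/n)^{\times}$. Let $\sigma:\zeta\mapsto\zeta^5$, $\tau:\zeta\mapsto\zeta^{-1}$ and $\rho=\sigma-1+2(\tau-1)$. Let $u,w\in L_K^{\times}$ satisfy $u^{\tau}=u$ and $w^{1+\tau}=u^{\sigma-1}$. Then some class in $H^1(K,\Z/n)$ has a resolvent $x$ such that
\[x^{1+\tau}=u^m\quad\text{and}\quad x^{\rho}=w^m,\qquad\text{with $m$ odd}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $L_{K^s}^{\times}$ is a product of $D$ copies of $(K^s)^{\times}$, which $\sigma$ permutes cyclically. Hence $\sigma-g$ is surjective, and its kernel $S$ is cyclic of order $g^D-1$. The Sylow $p$-subgroup of $S$ is therefore $\Z/n$. Choose $m\equiv1\pmod p$ divisible by $|S|/n$, choose $y$ with $y^{\sigma-g}=t$, and put $x=y^m$. For $\gamma\in\Gal(K^s/K)$ we have $\gamma(y)/y\in S$, so that $\gamma(x)/x\in\Z/n$. The cocycle $\gamma\mapsto\gamma(x)/x$ is the required class.

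(2) Here $\Gamma=\langle\sigma\rangle\times\langle\tau\rangle$, and $\sigma$ has order $D=n/4$. The kernel $T^1$ of $1+\tau$ on $L_{K^s}^{\times}$ is a product of $D$ copies of $(K^s)^{\times}$ permuted cyclically by $\sigma$, and $\rho$ acts on it as $\sigma-5$. So $\rho$ is surjective on $T^1$, with a cyclic kernel $S$ of order $5^D-1=nm$, where $m$ is odd. The Sylow $2$-subgroup of $S$ is $\Z/n$.

Choose $y_0\in L_{K^s}^{\times}$ with $y_0^{1+\tau}=u$. Since $\rho(1+\tau)=(\sigma-1)(1+\tau)$, we have $w/y_0^{\rho}\in T^1$. Multiplying $y_0$ by a suitable element of $T^1$, we get $y$ with $y^{1+\tau}=u$ and $y^{\rho}=w$. Then $\gamma(y)/y\in S$ for all $\gamma$, and we conclude as before with $x=y^m$.
\end{proof}

\subsection{Trading ramification for inseparability}

A totally ramified extension of degree $p^m$ is easily turned by base change into one whose residue extension is generated by a single $p^m$-th root. What we need instead is a residue extension generated by $m$ independent $p$-th roots.

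\begin{prop}\label{prop:base}
Let $k$ be a valued field of characteristic zero, with residue field $\kappa$ of characteristic $p$. Let $L/k$ be a totally ramified abelian extension with group $\Gamma=P\times\Delta$, where $P$ is the Sylow $p$-subgroup. Then there are a valued field $E\supset L$, a uniformizer $c$ of $E$, and an extension to $E$ of the action of $\Gamma$ which preserves the valuation and fixes $c$, such that the fields $k'=E^{\Gamma}$ and $F=\ov E$ have the following properties.
\begin{enumerate}
\item The field $F$ is purely transcendental over $\kappa$, and $[F:\ov{k'}]=|\Gamma|$.
\item The group $P$ acts trivially on $F$, the group $\Delta$ acts faithfully, and $F^p$ is contained in the residue field of $E^P$.
\end{enumerate}
If $p=2$ and $\Gamma=P=\langle\sigma\rangle\times\langle\tau\rangle$ with $\tau$ of order $2$, then we can also require:
\begin{enumerate}
\item[(3)] One has $2\in c^2\OO_E$, the element $\sigma$ acts trivially on $\OO_E/c^3\OO_E$, and there is $\beta\in\OO_E$ fixed by $\sigma$ such that $\beta+\tau(\beta)=c\theta$ for a unit $\theta$.
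\end{enumerate}
\end{prop}

\begin{proof}
Write $P$ as a direct product of nontrivial cyclic groups $\langle\sigma_i\rangle$ of orders $d_i$. Fix positive integers $e_i$, and a positive integer $N$ larger than all the $e_id_i$. Let $\pi$ be a uniformizer of $L$, and normalize the valuation by $v(\pi)=N$. Then $v(p)\geq N$.

Let $c$ be a variable fixed by $\Gamma$, and extend $v$ to $L(c)$ by $v(\sum a_jc^j)=\min_j(v(a_j)+j)$. Then $c$ is a uniformizer, and the residue field is $\kappa(z)$, where $z$ is the class of $\pi/c^N$. The group $\Delta$ multiplies $z$ by the tame character, so it acts faithfully on $\kappa(z)$. Since $P$ is the wild inertia group, every $\gamma\in P$ satisfies $v(\gamma(f)-f)\geq v(f)+N$ for all $f\in L$, hence for all $f\in L[c]$, hence for all $f\in L(c)$.

For each $i$, adjoin $d_i$ further variables, permuted cyclically by $\sigma_i$ and fixed by $\Delta$ and by the other generators of $P$. Call $E$ the resulting field. Let $X_i$ be one of the variables in the $i$-th set, and put
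\[Y_{i,l}=\nu_i^{\,l}(X_i),\qquad\text{where }\nu_i=c^{-e_i}(\sigma_i-1).\]
The $Y_{i,l}$ with $0\leq l<d_i$ are algebraically independent generators of $E$ over $L(c)$. We give $E$ the Gauss valuation in these variables. Then $c$ is a uniformizer and $F=\kappa(z,Y_{i,l})$. The relation $\sigma_i^{d_i}=1$ reads
\[Y_{i,d_i}=-\sum_{0<l<d_i}\binom{d_i}{l}c^{(l-d_i)e_i}Y_{i,l},\]
and all coefficients on the right have positive valuation. So $\nu_i$ acts on the variables $Y_{i,l}$ by an integral matrix over $\Q(c)$, which is a nilpotent Jordan block modulo $c$. In particular, $\sigma_i=1+c^{e_i}\nu_i$ preserves $v$ and acts trivially on $\OO_E/c^{e_i}\OO_E$.

Now let $p^j<d_i$ and $\gamma=\sigma_i^{p^j}$. On the variables $Y_{i,l}$ we have $\gamma\equiv1+c^{e_ip^j}\nu_i^{\,p^j}$ modulo $p$. On $\OO_{L(c)}$ we have $\gamma\equiv1$ modulo $c^N$. Since $N>e_ip^j$, the operator $c^{-e_ip^j}(\gamma-1)$ preserves $\OO_E$, and it induces a derivation $\partial_{i,j}$ of $F$. This derivation kills $\kappa(z)$ and the $Y_{i',l}$ with $i'\neq i$, and
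\[\partial_{i,j}(Y_{i,l})=\begin{cases}Y_{i,l+p^j}&\text{if }l+p^j<d_i,\\0&\text{otherwise.}\end{cases}\]
Evaluating on the elements $Y_{i,d_i-1-p^j}$ gives a triangular matrix with nonzero diagonal. Thus the $\partial_{i,j}$ are linearly independent over $F$, and there are $\log_p|P|$ of them. Their common field of constants $F_1$ contains $F^p$, and so $[F:F_1]\geq|P|$.

On the other hand, the residue field of $E^P$ is contained in $F_1$, and $F$ has degree at most $|P|$ over it. So this residue field equals $F_1$, and $[F:F_1]=|P|$. As $F/F_1$ is purely inseparable, $\Delta$ acts faithfully on $F_1$, whence $[F_1:\ov{k'}]=|\Delta|$. This proves (1) and (2).

For (3), take $\sigma_1=\tau$ with $e_1=1$ and, if $\sigma\neq1$, take $\sigma_2=\sigma$ with $e_2=3$. Then $v(2)\geq N>2$, and $\beta=Y_{1,0}$ satisfies $\beta+\tau(\beta)=cY_{1,1}+2\beta$.
\end{proof}

\begin{notation}\label{not:adm}
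In the situation of Proposition \ref{prop:base}, we call a complete valued extension $M$ of $k'$ \emph{admissible} if $c$ is a uniformizer of $M$ and $\ov M$ is contained in a purely transcendental extension of $\ov{k'}$. We then put
\[R=\OO_E\otimes_{\OO_{k'}}\OO_M\qquad\text{and}\qquad F_{\ov K}=F\otimes_{\ov{k'}}\ov K\quad\text{for }k'\subset K\subset M.\]
\end{notation}

Each $F_{\ov K}$ is a field, and $E=L\otimes_kk'$ by Galois descent. Hence $R$ is a complete discrete valuation ring with uniformizer $c$, residue field $F_{\ov M}$ and fraction field $L_M$.

Let $E'$ be a field between $k'$ and $E$. By (1), its residue field has degree $[E':k']$ over $\ov{k'}$. So lifting a basis of $\ov{E'}$ gives a basis of $\OO_{E'}$ over $\OO_{k'}$, which we call an \emph{integral basis}. Reading coordinates in an integral basis of $E$, we see that
\begin{equation}\label{eq:res}
\text{the residue of an element of $R\cap L_K$ belongs to $F_{\ov K}$.}
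\end{equation}

Groups of order prime to $p$ are handled by specialization, in the spirit of \cite{BRV}.

\begin{prop}\label{prop:tame}
Let $B$ be a finitely generated purely transcendental extension of $\ov{k'}$, and let $H$ be a group of order prime to $p$. There are an admissible field $M$ with $B\subset\ov M$ and a class $\eta\in H^1(M,H)$ with the following property. If $\eta$ is defined over a field $K$ with $k'\subset K\subset M$ and $B\subset\ov K$, then
\[\trdeg_{k'}K\geq\trdeg_{\ov{k'}}B+\ed_B(H).\]
\end{prop}

\begin{proof}
Write $B=\ov{k'}(t_1,\ldots,t_l)$, and give $k'(t_1,\ldots,t_l)(y_h)_{h\in H}$ the Gauss valuation. The group $H$ acts faithfully on the residue field $B(y_h)$, so this field is unramified over its field of $H$-invariants. Let $M$ be the completion of the latter. It is admissible, with $\ov M=B(y_h)^H$. It carries an unramified class $\eta$ whose residue class $\ov\eta$ is the torsor of (F2).

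Suppose that $\eta$ comes from a class $\eta_0$ over $K$, and let $\widehat K\subset M$ be the completion of $K$. Since $p\nmid|H|$, the class $\eta_0$ is tame over $\widehat K$. The fields $\widehat K$ and $M$ have the common uniformizer $c$, so the inertia group of $M$ maps onto the tame inertia group of $\widehat K$. Hence $\eta_0$ is unramified, and $\ov\eta$ is defined over $\ov K$. By (F2), $\trdeg_B\ov K\geq\ed_B(H)$. We conclude with the inequality $\trdeg_{k'}K\geq\trdeg_{\ov{k'}}\ov K$.
\end{proof}

\section{Cyclic torsors with prescribed residual parameters}

In this section, $k$ is a valued field of characteristic zero and residue characteristic $p$ which contains $\zeta_p$. We assume that $L=k(\zeta_{p^a})$ is totally ramified of degree $p^{a-1}$ over $k$. We fix $E$, $k'$ and $c$ as in Proposition \ref{prop:base}, together with an admissible field $M$. Here $\Gamma=P$, so that
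\begin{equation}\label{eq:scalar}
\text{$\Gamma$ acts trivially on $F_{\ov M}$, and every $p$-th power in $F_{\ov M}$ lies in $\ov M$.}
\end{equation}

We begin with odd primes, for which the argument is very short.

\begin{prop}\label{prop:odd}
Suppose that $p$ is odd. Given $p^{a-1}-1$ elements of $\ov M$, there is a class $\alpha\in H^1(M,\Z/p^a)$ with the following property. If $\alpha$ is defined over a field $K$ with $k'\subset K\subset M$, then $\ov K$ contains the given elements.
\end{prop}

\begin{proof}
Put $d=p^{a-1}$. Let $b_1=1,b_2,\ldots,b_d$ be an integral basis of $E$, and let $t_2,\ldots,t_d\in\OO_M$ lift the given elements. Then $t=1+\sum_{j\geq2}t_jb_j$ is a unit of $R$. The group $\Gamma$ is generated by $\sigma:\zeta\mapsto\zeta^{1+p}$, and Lemma \ref{lem:exist}(1) applies with $g=1+p$. Let $\alpha$ be the class that it attaches to $t$.

If $\alpha$ is defined over $K$, then Lemma \ref{lem:descent} gives $h\in L_M^{\times}$ such that
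\[t^mh^{\sigma-1-p}\in L_K.\]
Since $c\in K$, we may divide $h$ by a power of $c$ and assume that it is a unit of $R$. The residue of the element above is then $\ov t^{\,m}\ov h^{\,-p}$. By \eqref{eq:scalar} and the congruence $m\equiv1\pmod p$, it equals $\lambda\ov t$ for some $\lambda\in\ov M^{\times}$. Its coordinates $\lambda,\lambda\ov t_2,\ldots,\lambda\ov t_d$ lie in $\ov K$ by \eqref{eq:res}, and so do their ratios.
\end{proof}

For $p=2$ the group $\Gamma$ need not be cyclic, and about half of the parameters have to be read modulo $c^2$. We assume now that $p=2$ and $a\geq2$. We take $\sigma$, $\tau$ and $\rho$ as in Lemma \ref{lem:exist}(2), and we choose $E$ so that Proposition \ref{prop:base}(3) holds.

\begin{prop}\label{prop:two}
Let $n\geq2$ be a divisor of $2^a$. Given $n/2-1$ elements of $\ov M$, there is a class $\alpha\in H^1(M,\Z/n)$ with the following property. If $\alpha+\gamma$ is defined over a field $K$ with $k'\subset K\subset M$, for some class $\gamma$ with values in the subgroup of order $2$, then $\ov K$ contains the given elements.
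\end{prop}

\begin{proof}
There is nothing to prove for $n=2$. Let $n=4D$, and put $L'=k(\zeta_n)$. Let $E^+$ be the subfield of $L'\otimes_kk'\subset E$ fixed by $\tau$. Choose an integral basis $b_1=1,b_2,\ldots,b_D$ of $E^+$, and put $R^+=\bigoplus_j\OO_Mb_j$. This is a complete discrete valuation ring. The element $\beta$ is fixed by $\sigma$, so it lies in $k(\zeta_4)\otimes_kk'\subset L'_M$. For the same reason, $\theta$ and $\beta^{1+\tau}$ lie in $\OO_{k'}$.

Lift the given elements to $t_2,\ldots,t_D,s_1,\ldots,s_D\in\OO_M$, and set
\[u=1+\sum_{j\geq2}t_jb_j,\qquad s=\sum_{j\geq1}s_jb_j,\qquad b=1+s\beta.\]
We have $\tau(b)-b\equiv cs\theta\pmod{c^2}$. If $b$ were divisible by $c$, then $\tau(b)-b$ would be divisible by $c^2$. This would give $\ov s=0$ and $\ov b=1$, a contradiction. So $b$ is a unit, and
\begin{equation}\label{eq:omega}
b^{\tau-1}\equiv1+c\,\omega\pmod{c^2},\qquad\text{where }\omega=\frac{s\theta}{1+s\beta}.
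\end{equation}

Next, $u$ is a unit and $u^{\sigma-1}\in1+c^3R^+$. For $r\in R^+$ we have
\[(1+c^2r\beta)^{1+\tau}=1+c^3\bigl(\theta r+c\beta^{1+\tau}r^2\bigr).\]
By Hensel's lemma, we can choose $r$ so that this equals $u^{\sigma-1}$. Then $w=b^{\tau-1}(1+c^2r\beta)$ satisfies $w^{1+\tau}=u^{\sigma-1}$. Let $\alpha$ and $x$ be the class and the resolvent that Lemma \ref{lem:exist}(2) attaches to $(u,w)$.

Let $\gamma$ be the quadratic character of $M(\sqrt{\mu})$, where $\mu\in M^{\times}$, and suppose that $\alpha+\gamma$ is defined over $K$. This class has the resolvent $x\sqrt{\mu}$. Both $1+\tau$ and $\rho$ kill $\zeta_n$, and $\rho$ also kills scalars. So Lemma \ref{lem:descent} gives $h\in(L'_M)^{\times}$ such that
\[u'=\mu\,u^mh^{1+\tau}\qquad\text{and}\qquad w'=w^mh^{\rho}\]
belong to $L'_K$. This remains true if we divide $\mu$ and $h$ by powers of $c$, so we may assume that they are units.

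By \eqref{eq:scalar}, the residue $\ov\mu\,\ov u^{\,m}\ov h^{\,2}$ of $u'$ lies in $\ov M^{\times}\ov u$. As in the previous proof, it follows that $\ov t_2,\ldots,\ov t_D\in\ov K$.

Since $2\in c^2R$, the square of an element of $1+cR$ lies in $1+c^2R$. Hence $w^m\equiv w$ and $h^{\rho}=h^{\sigma-1}(h^{\tau-1})^2\equiv1$ modulo $c^2$. By \eqref{eq:omega}, the element $(w'-1)/c$ of $R\cap L_K$ has residue $\ov\omega$. Thus $\ov\omega\in F_{\ov K}$ by \eqref{eq:res}. Since $\theta-\omega\beta=\theta/b$ is a unit, we obtain
\[\ov s=\frac{\ov\omega}{\ov\theta-\ov\omega\ov\beta}\in F_{\ov K}.\]
So the coordinates $\ov s_1,\ldots,\ov s_D$ of $\ov s$ lie in $\ov K$ as well.
\end{proof}

\section{Groups of order $p^aq^b$}

Throughout this section, $p$ and $q$ are distinct primes such that $q$ is odd and
\begin{equation}\label{eq:wief}
p^{q-1}\not\equiv1\pmod{q^2}.
\end{equation}
This condition says that $[\mathbb{F}_p(\zeta_{q^b}):\mathbb{F}_p(\zeta_q)]=q^{b-1}$ for all $b\geq1$. Let $B$ be any subfield of a purely transcendental extension of $\mathbb{F}_p(\zeta_q)$. Then (F1) and (F3) give
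\begin{equation}\label{eq:tame}
\ed_B\Bigl(\prod_j\Z/q^{b_j}\Bigr)\geq\sum_jq^{b_j-1}.
\end{equation}

\subsection{Over cyclotomic fields}

\begin{thm}\label{thm:cyclo}
Let $k=\Q(\zeta_{pq})$. Then $\ed_k(\Z/p^aq^b)=p^{a-1}+q^{b-1}-1$ for all $a,b\geq1$.
\end{thm}

\begin{proof}
Give $k$ a valuation above $p$. Its residue field is $\mathbb{F}_p(\zeta_q)$, and $k(\zeta_{p^i})/k$ is totally ramified of degree $p^{i-1}$ for every $i\geq1$. We may thus apply Section 2 with $L=k(\zeta_{p^a})$, or with $L=k(\zeta_4)$ if $p^a=2$.

Let $B$ be the rational function field in $p^{a-1}-1$ variables over $\ov{k'}$. Let $M$ and $\eta$ be given by Proposition \ref{prop:tame} for $H=\Z/q^b$. Let $\alpha\in H^1(M,\Z/p^a)$ be the class attached to the variables of $B$ by Proposition \ref{prop:odd} or \ref{prop:two}. If $(\alpha,\eta)$ is defined over a field $K\supset k'$, then $B\subset\ov K$. By Proposition \ref{prop:tame} and \eqref{eq:tame},
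\[\trdeg_{k'}K\geq(p^{a-1}-1)+q^{b-1}.\]
The lower bound now follows from (F1).

The upper bound is Wong's inequality \eqref{eq:wong}, of which we recall a proof. Let $\ell\in\{p,q\}$ and let $n>1$ be a power of $\ell$. The group $G=\Z/n$ is contained in the torus $T=\mathrm{R}_{k(\zeta_n)/k}\Gm$ of dimension $n/\ell$, and it meets the scalar subtorus $S=\Gm$ in $\Z/\ell$. By Hilbert's Theorem 90, every $\alpha\in H^1(K,G)$ is the image of a point $z\in(T/G)(K)$ under the connecting homomorphism $\delta$. The image of $z$ in $T/SG$ is rational over a field $K_0$ of transcendence degree at most $n/\ell-1$. It lifts to a point $z_0\in(T/G)(K_0)$, because $SG/G\simeq\Gm$. Then $\alpha-\delta(z_0)=\delta(z/z_0)$ comes from $H^1(K,\Z/\ell)$.

Applying this to both primes, we write every class in $H^1(K,\Z/p^aq^b)$ as the sum of a class depending on at most $p^{a-1}+q^{b-1}-2$ parameters and a class with values in $\Z/pq$. By Kummer theory, the latter depends on at most one parameter.
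\end{proof}

\begin{rem}
When $p$ and $q$ are both odd, their roles can be exchanged. The formula of Theorem \ref{thm:cyclo} then holds unless $(p,q)$ is a double Wieferich pair, a case which we leave undecided.
\end{rem}

\subsection{Over the rational numbers}

Over $\Q$, the two Sylow subgroups can no longer share a parameter. We see this by adding ramification, following an idea of Buhler and Reichstein \cite[Section 5]{BR}. Valuations of higher rank are allowed in the proof of the next lemma.

\begin{lemma}\label{lem:twist}
Let $k'\subset M$ be fields of characteristic zero, and suppose that the only roots of unity in $M$ are $\pm1$. Let $G$ be a group whose $2$-torsion subgroup $C=G[2]$ has rank $r$, and let $\xi\in H^1(M,G)$. Then there is $\gamma\in H^1(M,C)$ such that $\xi+\gamma$ is defined over an intermediate field $K$ with
\[\trdeg_{k'}K\leq\ed_{k'}(G)-r.\]
\end{lemma}

\begin{proof}
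For $g\in C$ and a nonzero element $f$ of a field, write $(f)g$ for the quadratic character of $\sqrt f$ followed by the map $1\mapsto g$. Let $g_1,\ldots,g_r$ be a basis of $C$. Give $M_1=M((z_1))\cdots((z_r))$ its henselian valuation with value group $\Z^r$ and residue field $M$. The class
\[\chi=\xi+\sum_j(z_j)g_j\in H^1(M_1,G)\]
comes from a class $\chi_1$ over a subfield $K_1\supset k'$ with $\trdeg_{k'}K_1\leq\ed_{k'}(G)$. Replacing $K_1$ by its henselization inside $M_1$, we may assume that it is henselian. Let $K\subset M$ be its residue field. Let $f_1,\ldots,f_l\in K_1$ be elements whose values form a basis of its value group $\Lambda\subset\Z^r$.

The inertia group of $K_1$ is $I=\mathrm{Hom}(\Lambda,\widehat\Z(1))$, and conjugation acts on it through the cyclotomic character of $K$. Since $\chi_1$ is invariant under conjugation, $K$ contains the roots of unity whose order is the exponent of $\chi_1(I)$. Hence $\chi_1(I)\subset C$, and we can write
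\[\chi_1=\xi_0+\sum_{i=1}^l(f_i)g_i',\qquad\text{with }\xi_0\in H^1(K,G)\text{ and }g_i'\in C.\]
The $g_i'$ generate $\chi_1(I)$. This group contains the image under $\chi$ of the inertia group of $M_1$, which is $C$. Therefore $l\geq r$, and Abhyankar's inequality gives $\trdeg_{k'}K\leq\ed_{k'}(G)-r$.

In $M_1$, each $f_i$ is the product of a monomial in the $z_j$, an element $\mu_i\in M^{\times}$ and a square. The sum of the subgroups $H^1(M,G)$ and $(z_j)C$ of $H^1(M_1,G)$ is direct. Comparing components in $H^1(M,G)$, we find that $\xi=\xi_0+\sum_i(\mu_i)g_i'$ over $M$.
\end{proof}

We can now prove our main result.

\begin{thm}\label{thm:Q}
Let $q$ be an odd prime such that $2^{q-1}\not\equiv1\pmod{q^2}$, and let
\[G=\prod_{i=1}^r\Z/2^{a_i}\times\prod_j\Z/q^{b_j},\qquad a_i,b_j\geq1.\]
Then $\ed_{\Q}(G)\geq\sum_i2^{a_i-1}+\sum_jq^{b_j-1}$. For $q=3$, this is an equality.
\end{thm}

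\begin{proof}
We apply Section 2 to $k=\Q$ with its $2$-adic valuation and to $L=\Q(\zeta_{2^a})$, where $a\geq2$ is at least as large as all the $a_i$. Let $B$ be the rational function field over $\ov{k'}$ in $r$ sets of variables, the $i$-th of which has $2^{a_i-1}-1$ elements. Let $M$ and $\eta$ be given by Proposition \ref{prop:tame} for $H=\prod_j\Z/q^{b_j}$. Let $\alpha_i\in H^1(M,\Z/2^{a_i})$ be attached to the $i$-th set of variables by Proposition \ref{prop:two}, and put
\[\xi=(\alpha_1,\ldots,\alpha_r,\eta)\in H^1(M,G).\]

The field $M$ does not contain $\zeta_4$, because $L_M$ is a field. It contains no nontrivial root of unity of odd order, because $\mathbb{F}_2$ is algebraically closed in $\ov M$. So Lemma \ref{lem:twist} applies. It provides a field $K$ with $\trdeg_{k'}K\leq\ed_{k'}(G)-r$, and classes $\gamma_i$ with values in the subgroups of order $2$, such that $\eta$ and all the $\alpha_i+\gamma_i$ are defined over $K$. By Proposition \ref{prop:two}, we have $B\subset\ov K$. Then (F1), Proposition \ref{prop:tame} and \eqref{eq:tame} yield
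\[\ed_{\Q}(G)-r\;\geq\;\trdeg_{k'}K\;\geq\;\sum_{i=1}^r(2^{a_i-1}-1)+\sum_jq^{b_j-1}.\]
For $q=3$, the opposite inequality follows from \eqref{eq:ledet} and (F1).
\end{proof}

\begin{example}
The Sylow subgroups of $\Z/72$ have essential dimensions $4$ and $3$, both over $\Q$ and over $\Q(\zeta_3)$. The group $\Z/72$ itself has essential dimension $7$ over $\Q$, by Theorem \ref{thm:Q}, and $6$ over $\Q(\zeta_3)$, by Theorem \ref{thm:cyclo}.
\end{example}

\section{Cyclic groups of prime power order over $\Q$}

Over $\Q$, the extension generated by $\zeta_{p^a}$ also has a tame part, of degree $p-1$. We show that for $p\geq5$ it forces at least two parameters in addition to the $p^{a-1}-1$ rigid ones. The last step of the proof is close to the study of infinitesimal group schemes of essential dimension one by Tossici and Vistoli \cite{TV} and by Fakhruddin \cite{Fa}. The case $a=1$ of the statement is already in \cite{BR}.

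\begin{thm}\label{thm:ppower}
For every prime $p\geq5$ and every $a\geq1$, one has $\ed_{\Q}(\Z/p^a)\geq p^{a-1}+1$.
\end{thm}

\begin{proof}
Put $d=p^{a-1}$, and apply Proposition \ref{prop:base} to $k=\Q$ and $L=\Q(\zeta_{p^a})$. Let $g>1$ be a primitive root modulo $p^2$, so that $\sigma:\zeta\mapsto\zeta^g$ generates $\Gamma$ and Lemma \ref{lem:exist}(1) applies.

Let $F_0$ and $F_1$ be the residue fields of $E^{\Delta}$ and $E^P$. The extension $F_1/\ov{k'}$ is cyclic of degree $p-1$, with group generated by $\sigma$. The extension $F_0/\ov{k'}$ is purely inseparable of degree $d$. Hence $F=F_0\otimes_{\ov{k'}}F_1$. Choose bases $(b_i)$ of $F_0$ and $(\lambda_l)$ of $F_1$ over $\ov{k'}$. With new variables $t_{il}$ and $y_l$, put
\[B=\ov{k'}(t_{il}),\qquad\xi=\sum_{i,l}t_{il}b_i\lambda_l,\qquad\mu=\sum_ly_l\lambda_l.\]
Let $M$ be the completion of $k'(t_{il},y_l)$ for the Gauss valuation. It is admissible, with $\ov M=B(y_l)$. Lift $\xi\mu$ to a unit $t\in R$, and let $\alpha$ be the class attached to $t$ by Lemma \ref{lem:exist}(1). Suppose that $\alpha$ is defined over $K\supset k'$. It suffices to prove that $\trdeg_{\ov{k'}}\ov K\geq d+1$.

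As in Proposition \ref{prop:odd}, we have $t^mh^{\sigma-g}\in L_K$ for some unit $h\in R$. Put
\[\varepsilon=\sum_{j=0}^{p-2}g^{p-2-j}\sigma^j,\qquad\text{so that}\qquad(\sigma-g)\varepsilon=\sigma^{p-1}-g^{p-1}.\]
The element $\sigma^{p-1}\in P$ acts trivially on $F_{\ov M}$, so $(\sigma-g)\varepsilon$ maps $F_{\ov M}^{\times}$ into its subgroup of $p$-th powers. The residue $f$ of $(t^mh^{\sigma-g})^{\varepsilon}$ therefore satisfies
\begin{equation}\label{eq:f}
f\in F_{\ov K},\qquad f\in\xi^{\varepsilon}\mu^{\varepsilon}\,(F_{\ov M}^{\times})^p,\qquad f^{\sigma-g}\in(F_{\ov M}^{\times})^p.
\end{equation}

Write $\xi^{\varepsilon}=\sum_ir_ib_i$ with $r_i\in F_1B$. The coordinates in the basis $(b_i)$ of the elements $\sigma^j(\xi)$, $0\leq j\leq p-2$, are obtained from the $t_{il}$ by an invertible linear substitution over $F_1$. They are thus algebraically independent over $F_1$. Now $\xi^{\varepsilon}$ is the product of $\sigma^{p-2}(\xi)$ and a nonzero element involving only the other conjugates. So $r_1,\ldots,r_d$ are algebraically independent over $F_1$.

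Both $\mu^{\varepsilon}$ and the $p$-th powers lie in $F_1\ov M$. By \eqref{eq:f}, the ratios $r_i/r_1$ are therefore the ratios of the coordinates of $f$, and they belong to $F_1\ov K$. Since they also belong to $F_1B$, we get
\[\trdeg_{\ov{k'}}\ov K\geq d-1+\trdeg_B(B\ov K).\]

Suppose, for a contradiction, that $\trdeg_B(B\ov K)\leq1$. Let $\Omega$ be an algebraic closure of $FB$, and consider the subfield $N=\Omega\ov K$ of $\Omega(y_l)$. The linear forms $\mu_j=\sigma^j(\mu)$, $0\leq j\leq p-2$, are independent generators of $\Omega(y_l)$. By \eqref{eq:f}, we have $f\in N$ and, taking differentials over $\Omega$,
\begin{equation}\label{eq:dlog}
\frac{df}{f}=\sum_{j=0}^{p-2}g^{p-2-j}\,\frac{d\mu_j}{\mu_j}\neq0.
\end{equation}
So $N$ has transcendence degree one over $\Omega$, and it is the function field of $\mathbb{P}^1_{\Omega}$ by L\"uroth's theorem. Moreover, \eqref{eq:dlog} shows that the differentials of $N$ inject into those of $\Omega(y_l)$. Hence an element of $N$ which is a $p$-th power in $\Omega(y_l)$ is already a $p$-th power in $N$.

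Extend $\sigma$ to an automorphism of $\Omega$ over $B$, and then to $\Omega(y_l)$ by fixing the $y_l$. It fixes $\ov K$, so it preserves $N$ and permutes the closed points of $\mathbb{P}^1_{\Omega}$. By \eqref{eq:f}, the element $\sigma(f)/f^g$ is a $p$-th power in $N$. Consequently, the set of nonzero classes modulo $p$ of the orders of $f$ at closed points is stable under multiplication by $g$. This set is not empty, since $f$ is not a $p$-th power. So it is all of $\mathbb{F}_p^{\times}$. Thus the form $df/f$ has at least $p-1\geq4$ poles on $\mathbb{P}^1_{\Omega}$. As its divisor has degree $-2$, it must have a zero.

Choose a generator $z$ of $N$ vanishing at such a zero. Then $df/f=\phi(z)\,dz$ for a rational function $\phi$ with $\phi(0)=0$. View $z$ as a nonconstant function on the projective space over $\Omega$ with affine coordinates $\mu_j$, and let $Z$ be a prime divisor on which it vanishes. At the generic point of $Z$, the forms $d\mu_j/\mu_j$ are a basis of the differentials with logarithmic poles along the coordinate hyperplanes and the hyperplane at infinity. In this basis, all coefficients of $\phi(z)\,dz$ vanish on $Z$. But by \eqref{eq:dlog} they are nonzero constants, which is the desired contradiction.
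\end{proof}

Together with \eqref{eq:ledet}, Theorem \ref{thm:ppower} shows that $\ed_{\Q}(\Z/p^a)=p^{a-1}$ if and only if $p\leq3$.

\end{document}
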